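\documentclass[a4paper,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\gp}[3]{(#1\cdot #2)_{#3}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\tr}{tr}

\title[Primitive stability and the $Q$-conditions in every rank]{Primitive stability and the $Q$-conditions for free groups of arbitrary rank}
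\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For representations of $F_2$ into the isometry group of a Gromov hyperbolic space, primitive stability is known to be equivalent to primitive displacement and to the $Q$-conditions. We determine what happens for $F_n$. For every $n\geq2$, a representation is primitive stable if and only if it is primitive displacing, if and only if it satisfies the strong $Q$-conditions and is convex cocompact on every proper free factor.

For $n\geq3$, examples in $\PSL_2(\C)$ show that the condition on free factors cannot be dropped, and that no fixed length threshold can replace the strong $Q$-conditions. We also show that no domain of discontinuity in the $\PSL_2(\C)$-character variety meets the boundary of the primitive stable locus.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

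Let $F_n$ be the free group of rank $n\geq2$, and let $X$ be a geodesic Gromov hyperbolic space, not necessarily proper. The group $\Out(F_n)$ acts on the character variety $\chi(F_n,\Isom(X))$. One would like to describe the \emph{domains of discontinuity} of this action, that is, the invariant open sets on which it is properly discontinuous. The main known constructions impose conditions on the \emph{primitive} elements of $F_n$, those belonging to a basis. This paper compares these conditions.

Given $\rho:F_n\to\Isom(X)$, we write $gx$ for $\rho(g)x$, and $\ell(g)=\inf_{x\in X}d(x,gx)$ for the translation length of $\rho(g)$. We fix a point $o\in X$ and a basis of $F_n$, and denote by $\|g\|$ the cyclically reduced length of $g$. We say that $\rho$ is \emph{convex cocompact} on a finitely generated subgroup $A$ if $h\mapsto ho$ is a quasi-isometric embedding of $A$. An element is \emph{hyperbolic} if it is nontrivial and $\rho$ is convex cocompact on the group it generates.

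\subsection{The \texorpdfstring{$Q$}{Q}-conditions}

Bowditch \cite{Bow98} and Tan, Wong and Zhang \cite{TWZ08} defined a domain of discontinuity in $\chi(F_2,\PSL_2(\C))$ using the traces of primitive elements. We use Fl\'echelles' formulation in terms of lengths \cite{Fle25}.

\begin{definition}
Let $\lambda>0$. A representation satisfies the \emph{$Q_\lambda$-conditions} if all primitive elements are hyperbolic, and those with $\ell(w)\leq\lambda$ form finitely many conjugacy classes. It satisfies the \emph{strong $Q$-conditions} if this holds for every $\lambda$.
\end{definition}

\subsection{Primitive displacement and primitive stability}

The next two conditions are quantitative. The second is due to Minsky \cite{Min13}.

\begin{definition}
A representation is \emph{primitive displacing} if there are $K,c>0$ such that every primitive $w$ is hyperbolic and satisfies $\ell(w)\geq K\|w\|-c$.
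\end{definition}

\begin{definition}
A representation is \emph{primitive stable} if the orbit map $g\mapsto go$ sends the axes of all primitive elements in the Cayley tree of $F_n$ to quasi-geodesics with uniform constants.
\end{definition}

Primitive stable characters form a domain of discontinuity \cite{Min13,Rem23}.

\subsection{Known implications}

Primitive stability implies primitive displacement, which implies the strong $Q$-conditions. The converses have been studied for $n=2$. They were obtained for $\PSL_2(\R)$ by Lupi \cite{Lup15}, and for $\PSL_2(\C)$ by Lee and Xu \cite{LX20} and Series \cite{Ser19}, building on \cite{TWZ08}. Schlich \cite{Sch22} showed that primitive displacement implies primitive stability in Gromov hyperbolic spaces. For $X=\HH^d$, Fl\'echelles \cite{Fle25} derived primitive stability from the $Q_\lambda$-conditions, with $\lambda$ depending on $\rho$, under a hypothesis called the half-length property. Schlich \cite{Sch25} then did so for all actions of $F_2$ on $\delta$-hyperbolic visibility spaces, with $\lambda$ an explicit multiple of $\delta$.

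These arguments depend on the Farey tessellation, which parametrizes the primitive classes of $F_2$. Fl\'echelles \cite[\S1.5]{Fle25} asks whether primitive stability and the $Q_\lambda$-conditions are equivalent for general $n$. Whether primitive displacement implies primitive stability for general $n$ is left open in \cite[\S6.2]{Rem23}.

\subsection{Results}

We answer both questions.

\begin{theorem}\label{thm:main}
Let $n\geq2$ and let $X$ be a geodesic Gromov hyperbolic space. For a representation $\rho:F_n\to\Isom(X)$, the following are equivalent:
\begin{enumerate}[(i)]
\item $\rho$ is primitive stable;
\item $\rho$ is primitive displacing;
\item $\rho$ satisfies the strong $Q$-conditions and is convex cocompact on every proper free factor of $F_n$.
\end{enumerate}
\end{theorem}

When $n=2$, the nontrivial proper free factors are generated by primitive elements, so (iii) reduces to the strong $Q$-conditions. In higher rank, the condition on free factors is needed, and so are all the values of $\lambda$.

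\begin{theorem}\label{thm:examples}
Let $n\geq3$.
\begin{enumerate}[(a)]
\item There is a discrete and faithful representation $F_n\to\PSL_2(\C)$ that satisfies the strong $Q$-conditions and is not primitive stable.
\item For every $\lambda>0$, there is a representation $F_n\to\PSL_2(\C)$ that satisfies the $Q_\lambda$-conditions, is convex cocompact on every proper free factor, and is not primitive stable.
\end{enumerate}
\end{theorem}

Thus Fl\'echelles' question has a negative answer as stated, and Theorem~\ref{thm:main} gives the corrected equivalence. For real hyperbolic spaces we can say exactly when no correction is needed.

\begin{corollary}\label{cor:Hd}
Let $n,d\geq2$. The strong $Q$-conditions are equivalent to primitive stability for representations $F_n\to\Isom(\HH^d)$ if and only if $n=2$ or $d=2$.
\end{corollary}

For $\PSL_2(\C)$, Theorem~\ref{thm:main} has further consequences. Call an element of $F_n$ \emph{simple} if it lies in a proper free factor.

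\begin{corollary}\label{cor:PSL}
Let $n\geq2$, and let $\mathcal{PS}\subset\Hom(F_n,\PSL_2(\C))$ be the set of primitive stable representations.
\begin{enumerate}[(a)]
\item $\mathcal{PS}$ is the interior of the set defined by the strong $Q$-conditions.
\item $\rho\in\mathcal{PS}$ if and only if all nontrivial simple elements are hyperbolic and, for every $\lambda$, those of length at most $\lambda$ form finitely many conjugacy classes.
\item Every point of $\partial\mathcal{PS}$ is a limit of representations sending some primitive element to an element of finite order. Hence no domain of discontinuity in $\chi(F_n,\PSL_2(\C))$ meets the boundary of the primitive stable locus.
\end{enumerate}
\end{corollary}

To prove Theorem~\ref{thm:main}, we replace the Farey tessellation by graphs of minimal length. Minimal carrier graphs were used in hyperbolic $3$-manifolds by White \cite{Whi02} and Souto \cite{Sou08}, and we borrow from Souto the idea of enlarging a subgraph of bounded size step by step. A related theorem of Kapovich and Weidmann \cite{KW03} and Arzhantseva \cite{Arz06} says that an action of $F_n$ is convex cocompact or has a short primitive element. These results give no control on the axis of a prescribed element. Our new ingredient is a constraint on the minimization: the graph must carry ``gates'' through which the axis of a given primitive element passes almost without turning. The gates of a minimizer can be moved with no loss in the constants, and this allows us to iterate.

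Section~\ref{sec:prelim} collects standard facts. The easy implications of Theorem~\ref{thm:main} are proved in Section~\ref{sec:easy}, and the remaining one in Section~\ref{sec:converse}. Section~\ref{sec:examples} proves Theorem~\ref{thm:examples}, Section~\ref{sec:lowdim} proves the corollaries, and Section~\ref{sec:questions} lists what remains open.

\section{Primitive elements and hyperbolic spaces}\label{sec:prelim}

\subsection{Free factors and Whitehead graphs}

Let $A$ be a proper free factor of $F_n$, and let $t$ belong to a basis of a complementary factor. We will often use that
\begin{equation}\label{eq:th}
\text{the elements $th$, for $h\in A$, are primitive and pairwise non-conjugate.}
\end{equation}
Since $\ell(th)\leq d(o,to)+d(o,ho)$, the strong $Q$-conditions imply that only finitely many $h\in A$ move $o$ by a bounded amount. In particular, for $X=\HH^d$ they imply that $\rho$ is discrete and faithful on $A$.

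The \emph{Whitehead graph} of a cyclically reduced word has the letters and their inverses as vertices, and an edge $\{x,y^{-1}\}$ for each cyclic subword $xy$. A graph is \emph{$2$-connected} if it is connected and has no cut vertex.

\begin{fact}[Whitehead, see \cite{Sta99}]\label{fact:Wh}
A nontrivial element of a nonabelian free group is not simple if and only if its Whitehead graph is $2$-connected in some basis. A simple closed curve on the boundary of a handlebody that represents a simple element is disjoint from some meridian.
\end{fact}

\subsection{Reminders on hyperbolic geometry}

We write $\gp xyz=\frac12(d(x,z)+d(y,z)-d(x,y))$, so that $\gp xyz+\gp xzy=d(y,z)$. Fix $\delta\geq1$ such that
\begin{equation}\label{eq:hyp}
\gp xzp\geq\min\{\gp xyp,\gp yzp\}-\delta
\end{equation}
for all points of $X$, and such that triangles are \emph{thin}: if $s\leq\gp yzx$, the points of $[x,y]$ and $[x,z]$ at distance $s$ from $x$ are at most $\delta$ apart.

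A map $f$ from the vertices of a simplicial tree $T$ to $X$ is \emph{short} if it sends adjacent vertices to points at most $1$ apart. A subtree is then \emph{$K$-straight} if
\[
d_T(p,q)\leq K\,\bigl(d(fp,fq)+1\bigr)
\]
for all its vertices $p,q$. The Morse lemma and the local-to-global principle take the following form.

\begin{fact}[{see \cite[Ch.~3]{CDP90}}]\label{fact:Morse}
For every $K$ there are $R(K)$, $L(K)$ and $K^*$ such that, for every short map $f$:
\begin{enumerate}[(i)]
\item if $[p,q]$ is $K$-straight, its image is within Hausdorff distance $R(K)$ of any geodesic $[fp,fq]$, and so $\gp{fp}{fq}{fv}\leq R(K)$ for all vertices $v\in[p,q]$;
\item if all segments with at most $L(K)$ edges are $K$-straight, then $T$ is $K^*$-straight.
\end{enumerate}
\end{fact}

The \emph{stable length} $\lim_k d(o,g^ko)/k$ is at most $\ell(g)$, differs from it by a bounded amount, and is positive exactly when $g$ is hyperbolic \cite[Ch.~10]{CDP90}.

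\begin{fact}[{see \cite[\S3]{CCMT15}}]\label{fact:Busemann}
A group of isometries fixing a point of $\partial X$ has a homogeneous quasimorphism $\beta$, the Busemann quasimorphism, such that $|\beta|$ is the stable length.
\end{fact}

Call a sequence $(x_j)$ in $X$ a \emph{chain} if, for all $j$,
\[
d(x_j,x_{j+1})\geq16\delta\qquad\text{and}\qquad\gp{x_{j-1}}{x_{j+1}}{x_j}\leq3\delta.
\]
In a chain, $\gp{x_i}{x_{j+1}}{x_j}\leq4\delta$ for $i<j$. Indeed, if this holds for $j-1$, then $\gp{x_i}{x_{j-1}}{x_j}\geq12\delta$, and \eqref{eq:hyp} gives it for $j$. Hence, for $i<k$,
\begin{equation}\label{eq:chain}
d(x_i,x_k)\geq\sum_{j=i}^{k-1}d(x_j,x_{j+1})-8\delta(k-i-1).
\end{equation}

\section{Primitive stability implies the \texorpdfstring{$Q$}{Q}-conditions}\label{sec:easy}

The following is essentially known, see \cite[Lemma 3.2]{Min13} and \cite[\S4]{Fle25}.

\begin{proposition}\label{prop:easy}
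In Theorem~\ref{thm:main}, (i) implies (ii), and (ii) implies (iii).
\end{proposition}

\begin{proof}
Under (i), the stable length of a primitive element $w$ is at least a fixed multiple of $\|w\|$, which gives (ii).

Assume (ii). The strong $Q$-conditions hold because finitely many conjugacy classes have bounded cyclic length. Let $A$ and $t$ be as in \eqref{eq:th}. Cyclic lengths in two bases of $F_n$ agree up to a bounded factor, so there is $K'>0$ with
\[
d(o,to)+d(o,ho)\geq\ell(th)\geq K'|h|-c
\]
for all $h\in A$, where $|h|$ is the word length in a basis of $A$. Thus $\rho$ is convex cocompact on $A$.
\end{proof}

\section{The \texorpdfstring{$Q$}{Q}-conditions imply primitive stability}\label{sec:converse}

In this section, $\rho$ satisfies condition (iii) of Theorem~\ref{thm:main}. All constants may depend on $n$, $\delta$ and $\rho$. They never depend on the primitive element $w$ under consideration. Actions on trees are simplicial and without inversions.

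\subsection{Preliminary results}

The first lemma follows the proof of \cite[Lemma 3.4]{Min13}.

\begin{lemma}\label{lm:finite}
For every $N$, there are finitely many conjugacy classes of tuples $(g_1,\dots,g_k)$ that extend to a basis of $F_n$ and satisfy $\max_i d(x,g_ix)\leq N$ for some $x\in X$.
\end{lemma}

\begin{proof}
The elements $g_i$ and $g_ig_j$, for $i\neq j$, are primitive of length at most $2N$. By the strong $Q$-conditions, their cyclic lengths are bounded by some $C$. In the Cayley tree, the distance between the axes of $g_i$ and $g_j$ is at most $\|g_ig_j\|/2$. So the $C$-neighborhoods of the axes meet pairwise, and have a common vertex by Helly's property for trees. After conjugating this vertex to the identity, each $g_i$ has word length at most $3C$.
\end{proof}

\begin{lemma}\label{lm:core}
For every $N$ there is $K_0$ with the following property. Let a nontrivial proper free factor $A$ act freely on a tree $S$ with at most $N$ orbits of edges, and let $f$ be a short $A$-equivariant map on $S$. Then
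\begin{enumerate}[(a)]
\item $S$ is $K_0$-straight;
\item $d(z,f(S))\leq K_0\,d(z,hz)$ for all $z\in X$ and $h\in A-\{1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A maximal tree of $S/A$ gives a vertex $v$ and a basis $(g_i)$ of $A$ with $d_S(v,g_iv)\leq2N$. Let $|\cdot|_g$ and $\|\cdot\|_g$ denote word length and cyclic length in this basis. By Lemma~\ref{lm:finite}, the basis is conjugate to one of finitely many tuples, each generating a group on which $\rho$ is convex cocompact. So there is $C=C(N)$ with $\|h\|_g\leq C\ell(h)$ for all $h\in A$.

Given $h\in A$, there is $s\in\{1,g_i^{\pm1}\}$ with $|h|_g\leq\|hs\|_g$. Therefore
\[
d_S(v,hv)\leq2N|h|_g\leq2NC\,\ell(hs)\leq2NC\bigl(d(fv,hfv)+2N\bigr).
\]
Every vertex is within $N$ of the orbit of $v$, so $S$ is $K$-straight for some $K=K(N)$. This proves (a).

For (b), put $r=R(K)+\delta$. Let $p\in f(S)$ be a closest point to $z$, which exists by (a). For every $q\in f(S)$ we have $\gp zqp\leq r$. Indeed, the point of $[p,z]$ at distance $\gp zqp$ from $p$ is within $\delta$ of $[p,q]$, hence within $r$ of $f(S)$.

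As $h^m$ moves each vertex of $S$ by at least $m$, (a) provides $m=m(N)$ such that $d(p,h^mp)\geq3r+2\delta$. Let $q=h^mp$ and $z'=h^mz$. Then $\gp{z'}pq\leq r$, so
\[
d(p,z')\geq\gp q{z'}p\geq2r+2\delta.
\]
Since $\gp zqp\leq r$, inequality \eqref{eq:hyp} gives $\gp z{z'}p\leq r+\delta$. Thus
\[
m\,d(z,hz)\geq d(z,z')\geq d(z,p)+d(p,z')-2r-2\delta\geq d(z,p).\qedhere
\]
\end{proof}

The next lemma is a form of irreducibility. The use of the Euclidean algorithm follows \cite[\S4.4]{Fle25}, and Busemann functions serve the same purpose in \cite[\S3]{Sch25}.

\begin{lemma}\label{lm:bounded}
For every basis $(g_1,\dots,g_n)$ of $F_n$ and every $N$, the set of $x\in X$ with $\max_i d(x,g_ix)\leq N$ is bounded.
\end{lemma}

\begin{proof}
By Lemma~\ref{lm:core}(b) for cyclic groups, this set lies within bounded distance of both $\gen{g_1}o$ and $\gen{g_2}o$. If it is unbounded, then $g_1$ and $g_2$ fix a common point of $\partial X$. Let $\beta$ be the quasimorphism on $\gen{g_1,g_2}$ given by Fact~\ref{fact:Busemann}, and $D$ its defect. It does not vanish on primitive elements.

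Start with $(u,v)=(g_1^{\pm1},g_2^{\pm1})$, with signs such that $\beta(u)>0>\beta(v)$. Repeatedly replace $u$ by $uv$ if $\beta(uv)>0$, and $v$ by $uv$ otherwise. Each entry is replaced infinitely often, because $\beta(u^jv)\to+\infty$ and $\beta(uv^j)\to-\infty$ as $j\to\infty$. The successive products are primitive and pairwise non-conjugate, so the strong $Q$-conditions force $|\beta|$ to tend to infinity along them. Eventually $\beta(u)>D+1$ and $\beta(v)<-D-1$ at every step. From then on, the positive number $\beta(u)-\beta(v)$ drops by at least $1$ at every step, which is absurd.
\end{proof}

\subsection{Frames}

A \emph{carrier} is a tree $T$ with a free cocompact action of $F_n$, together with a short equivariant map $f$. Its \emph{size} is the number of edges of $\Gamma=T/F_n$. Our goal is to find, for each primitive $w$, a carrier of bounded size in which the axis of $w$ is uniformly straight.

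For a set $P$ of edges, $\Gamma-P$ denotes $\Gamma$ with the interiors of these edges removed.

\begin{definition}
Let $w$ be primitive. A \emph{$w$-frame} $(T,f,\Delta,P)$ consists of a carrier $(T,f)$, a possibly empty subgraph $\Delta\subset\Gamma$, and a set $P$ of at most $3n-3$ edges of $\Gamma$ outside $\Delta$, such that:
\begin{enumerate}[(F1)]
\item all vertices of $\Delta$ have valence at least $2$ in $\Delta$, and all components of $\Delta$ have rank less than $n$;
\item each component of $\Gamma-P$ is a tree or deformation retracts onto a component of $\Delta$;
\item if $(v_j)$ are the initial vertices of the successive lifts of edges of $P$ crossed by the oriented axis of $w$ in $T$, then $(fv_j)$ is a chain.
\end{enumerate}
\end{definition}

The edges of $P$ and their lifts are called \emph{gates}. Condition (F3) is void if the axis crosses no gate. The components of $T$ minus the open gates are called \emph{pieces}, and $\widetilde\Delta$ is the preimage of $\Delta$ in $T$.

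Let $c(\Delta)$ be the sum of $2\operatorname{rank}-1$ over the components of $\Delta$, so that $0\leq c(\Delta)<2n$. If $\Delta\subsetneq\Delta'$ both satisfy (F1), then $c(\Delta)<c(\Delta')$. Indeed, the rank of a component of $\Delta'$ is at least the sum of the ranks of the components of $\Delta$ it contains, and it exceeds the rank of any proper connected subgraph.

A frame has \emph{type $(N,c)$} if $\Delta$ has at most $N$ edges and $c(\Delta)=c$. It is \emph{minimal} if it has the least size among $w$-frames of type $(N,c)$.

\begin{lemma}\label{lm:start}
If $w$ is primitive and $\ell(w)\geq16\delta$, there is a $w$-frame with $\Delta=\varnothing$.
\end{lemma}

\begin{proof}
Choose $x$ with $d(x,wx)\leq\ell(w)+1$. Suppose that $\gp{w^{-1}x}{wx}x\geq2\delta$. Let $y\in[x,wx]$ and $y'\in w^{-1}[x,wx]$ be at distance $2\delta$ from $x$. Then $d(y,y')\leq\delta$, so
\[
d(y,wy)\leq d(y,wy')+\delta=d(x,wx)-3\delta<\ell(w),
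\]
which is impossible. Hence $(w^jx)_j$ is a chain.

Let $\Gamma$ be the rose of a basis containing $w$, with its petals subdivided enough to define a short equivariant map sending the base vertex to $x$. Take the first edge of each petal as a gate.
\end{proof}

\subsection{Minimal frames are straight}

In this paragraph and the next, $(T,f,\Delta,P)$ is a minimal $w$-frame of type $(N,c)$.

The graph $\Gamma$ has no vertex of valence one. Such a vertex and its edge lie outside $\Delta$ and outside the image of the axis, so deleting them would give a smaller frame. The vertices of valence at least three therefore cut $\Gamma$ into at most $3n-3$ arcs, called \emph{branches}. By (F1), $\Delta$ is a union of branches.

Let $p,q$ be vertices of the same piece. A subsegment $\sigma\subset[p,q]$ is \emph{free} in $[p,q]$ if it has no edge in $\widetilde\Delta$, and each of its edges is the only edge of its orbit in $[p,q]$.

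\begin{lemma}\label{lm:exchange}
If $\sigma$ is free in $[p,q]$, it has at most $3n(d(fp,fq)+1)$ edges. If moreover its interior vertices have valence two, it has at most $d(fp,fq)+1$ edges.
\end{lemma}

\begin{proof}
A free segment crosses each edge of $\Gamma$ at most once, so the vertices of valence at least three cut it into at most $3n$ segments. It is thus enough to prove the second claim, and we may assume that $\sigma$ has an edge.

Attach to $T$, equivariantly, a new arc from $p$ to $q$ with $\max\{1,\lceil d(fp,fq)\rceil\}$ edges, and extend $f$ along a geodesic. Then remove the orbit of the interior of $\sigma$. To see that the result $T'$ is a tree, fill the loop formed by the new arc and $[p,q]$ with a $2$-cell, equivariantly. The resulting complex collapses onto $T$ through the new arcs. Since $\sigma$ is free, it also collapses onto $T'$ through the translates of $\sigma$.

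These collapses take place inside the pieces, and fix $\widetilde\Delta$ and the gates. So (F1) and (F2) still hold. The tree obtained by collapsing each piece to a point is unchanged, hence so is the sequence of oriented gates crossed by the axis of $w$. As $f$ is unchanged on the endpoints of the gates, (F3) holds too. We have built a $w$-frame of type $(N,c)$. By minimality, $\sigma$ has no more edges than the new arc.
\end{proof}

\begin{proposition}\label{prop:pieces}
There is $K_1=K_1(N)$ such that every piece is $K_1$-straight.
\end{proposition}

\begin{proof}
Let $p,q$ be vertices of a piece $Z$, and put $D=d(fp,fq)+1$. If $Z$ covers a tree of $\Gamma-P$, then $[p,q]$ is free in itself and Lemma~\ref{lm:exchange} applies.

Otherwise, $Z$ consists of a component $S$ of $\widetilde\Delta$ with finite trees attached. The stabilizer $A$ of $Z$ is that of $S$. It is a nontrivial proper free factor, and Lemma~\ref{lm:core} applies to $S$. Let $p_0,q_0$ be the projections of $p,q$ to $S$. If two edges of $Z-S$ are in the same orbit, the element relating them lies in $A$ and relates their projections. In particular, distinct edges with the same projection are in distinct orbits. So if $p_0=q_0$, then $[p,q]$ is again free in itself. Assume that $p_0\neq q_0$. We claim that
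\begin{equation}\label{eq:depth}
d_T(p,p_0)\leq CD\quad\text{and}\quad d_T(q,q_0)\leq CD,\qquad\text{where }C=3n(7nK_0+2).
\end{equation}

If no edge of $[p_0,p]$ is in the orbit of an edge of $[q_0,q]$, both segments are free in $[p,q]$, and the claim follows from Lemma~\ref{lm:exchange}. If some edge is, then $q_0=hp_0$ for a unique $h\in A-\{1\}$. Define $z$ by
\[
[p_0,z]=[p_0,p]\cap h^{-1}[q_0,q].
\]
The segments $[z,p]$ and $[hz,q]$ are free in $[p,q]$, so each has at most $3nD$ edges. It follows that $d(fz,hfz)\leq7nD$. By Lemma~\ref{lm:core}(b), some vertex $y\in S$ satisfies $d(fz,fy)\leq7nK_0D$. Now $[z,p_0]$ is free in $[z,y]$, so it has at most $3n(7nK_0+1)D$ edges, and so does its translate $[hz,q_0]$. This proves \eqref{eq:depth}.

Finally, \eqref{eq:depth} gives $d(fp_0,fq_0)+1\leq(2C+1)D$. Hence $d_T(p_0,q_0)\leq K_0(2C+1)D$ by Lemma~\ref{lm:core}(a).
\end{proof}

\begin{proposition}\label{prop:axis}
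There is $K_2=K_2(N)$ such that the axis of $w$ in $T$ is $K_2$-straight.
\end{proposition}

\begin{proof}
If the axis crosses no gate, it lies in a piece. Otherwise, let $(v_j)_{j\in\mathbb Z}$ be as in (F3), and put $x_j=fv_j$. Each segment $[v_j,v_{j+1}]$ consists of one edge followed by a segment in a piece, so it is $K$-straight for $K=2K_1+1$. Let $R=R(K)$.

It remains to consider $p\in[v_{i-1},v_i]$ and $q\in[v_k,v_{k+1}]$ with $i\leq k$. Put
\[
s=d(fp,x_i)+\sum_{j=i}^{k-1}d(x_j,x_{j+1})+d(x_k,fq).
\]
Then $d_T(p,q)\leq K(s+k-i+2)\leq2K(s+1)$. By Fact~\ref{fact:Morse}(i),
\begin{align*}
d(x_{i-1},fp)&\leq d(x_{i-1},x_i)-d(fp,x_i)+2R,\\
d(fq,x_{k+1})&\leq d(x_k,x_{k+1})-d(x_k,fq)+2R.
\end{align*}
Subtracting these from the bound \eqref{eq:chain} for $d(x_{i-1},x_{k+1})$, we get
\[
d(fp,fq)\geq s-8\delta(k-i+1)-4R\geq s/2-8\delta-4R.\qedhere
\]
\end{proof}

\subsection{Moving the gates}

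Fix an integer $B\geq R(K_2)+16\delta+1$. An edge of $\Gamma$ is \emph{deep} if it is the middle edge of an arc of $2B+1$ edges that contains no gate and lies in a branch outside $\Delta$. The point of the next lemma is that it recovers the constants $3\delta$ and $16\delta$ of a chain, however large $K_2$ is.

\begin{lemma}\label{lm:gates}
Let $P'$ be a set of deep edges, with at most one in each branch. Then (F3) holds with $P'$ in place of $P$.
\end{lemma}

\begin{proof}
Let $p,v,q$ be the initial vertices of three consecutive lifts of edges of $P'$ along the axis. Let $v^-,v^+$ be the vertices of the axis at distance $B$ before and after $v$. The vertices $p,v^-,v,v^+,q$ occur in this order.

The segment $[v^-,v^+]$ lies in a piece and is free in itself, and its interior vertices have valence two. By Lemma~\ref{lm:exchange}, $d(fv^-,fv^+)\geq2B-1$. Hence
\[
\gp{fv^-}{fv^+}{fv}\leq\tfrac12\qquad\text{and}\qquad d(fv,fv^\pm)\geq B-1.
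\]
By Proposition~\ref{prop:axis} and Fact~\ref{fact:Morse}(i),
\[
\gp{fp}{fv^-}{fv}=d(fv,fv^-)-\gp{fp}{fv}{fv^-}\geq B-1-R(K_2)\geq16\delta,
\]
and likewise $\gp{fq}{fv^+}{fv}\geq16\delta$. In particular, $d(fp,fv)\geq16\delta$. Applying \eqref{eq:hyp} twice gives
\[
\tfrac12\geq\gp{fv^-}{fv^+}{fv}\geq\min\{16\delta,\gp{fp}{fq}{fv}\}-2\delta,
\]
so $\gp{fp}{fq}{fv}\leq3\delta$.
\end{proof}

\begin{proposition}\label{prop:step}
Suppose that $\rho$ is not convex cocompact on $F_n$. For every $N$ there is $N'$ such that, if $w$ has a frame of type $(N,c)$, then either
\begin{enumerate}[(1)]
\item there is a carrier of size at most $N'$ in which the axis of $w$ is $K_2(N)$-straight, or
\item $w$ has a frame of type $(N',c')$ with $c'>c$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a minimal frame $(T,f,\Delta,P)$ of type $(N,c)$. Let $L\geq L(K_1)$ be an integer, and put
\[
M=(3n+L)(2B+1),\qquad N'=N+3nM.
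\]
Call a branch \emph{long} if it lies outside $\Delta$ and has at least $M$ edges. If no branch is long, (1) holds by Proposition~\ref{prop:axis}. So assume that some branch is long.

Removing from a long branch its gates and any $L$ further edges leaves an arc of at least $2B+1$ edges. Hence:
\begin{equation}\label{eq:avoid}
\text{each long branch has a deep edge outside any given set of $L$ edges.}
\end{equation}

Remove from $\Gamma$ the interiors of the long branches, and let $\Delta'$ be the largest subgraph of what remains in which all vertices have valence at least $2$. It contains $\Delta$ and has at most $N'$ edges. Its components have rank less than $n$, because they are proper subgraphs of $\Gamma$, which has no vertex of valence one. Let $P'$ consist of one deep edge in each long branch. Then $(T,f,\Delta',P')$ is a $w$-frame: (F2) holds by construction, and (F3) by Lemma~\ref{lm:gates}. If $\Delta'\neq\Delta$, we obtain (2).

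Suppose that $\Delta'=\Delta$. Then, for every choice of $P'$, this frame has type $(N,c)$ and the same size as before, so it is minimal. Given a segment of $T$ with at most $L$ edges, we can use \eqref{eq:avoid} to choose $P'$ avoiding its image. The segment then lies in a piece of the new frame, so it is $K_1$-straight by Proposition~\ref{prop:pieces}. By Fact~\ref{fact:Morse}(ii), $f$ is a quasi-isometric embedding of $T$. This contradicts the assumption on $\rho$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:easy}, it remains to show that (iii) implies (i). This is clear if $\rho$ is convex cocompact on $F_n$, so assume that it is not. The primitive elements with $\ell(w)<16\delta$ are hyperbolic and form finitely many conjugacy classes, so their axes are sent to uniform quasi-geodesics.

Let $w$ be any other primitive element. Start from the frame of Lemma~\ref{lm:start} and apply Proposition~\ref{prop:step} repeatedly. Since $c<2n$, alternative (1) occurs within $2n$ steps. So there are $N$ and $K$, independent of $w$, and a carrier $(T,f)$ of size at most $N$ in which the axis of $w$ is $K$-straight.

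A maximal tree of $\Gamma$ gives a vertex $v\in T$ and a basis $g=(g_i)$ of $F_n$ with $d(fv,g_ifv)\leq2N$. By Lemma~\ref{lm:finite}, after replacing $v$ by a translate, $g$ belongs to a fixed finite set of bases. By Lemma~\ref{lm:bounded}, $d(o,fv)\leq C$ for a uniform $C$.

Collapsing the lifts of the maximal tree maps $T$ onto the Cayley tree of $g$. This map sends $uv$ to $u$, does not increase distances, and sends the axis of $w$ onto the axis of $w$. So if $u,u'$ lie on the axis of $w$ in the Cayley tree of $g$, there are vertices $p,p'$ of its axis in $T$, within $N$ of $uv$ and $u'v$, such that
\[
|u^{-1}u'|_g\leq d_T(p,p')\leq K\bigl(d(uo,u'o)+2C+2N+1\bigr).
\]
Finally, the identity of $F_n$ is a quasi-isometry from the Cayley tree of $g$ to the standard one, with uniform constants since there are finitely many $g$. By the Morse lemma, the two axes of $w$ are at uniformly bounded Hausdorff distance. Hence $\rho$ is primitive stable.
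\end{proof}

\section{Counterexamples in rank at least three}\label{sec:examples}

\subsection{A cusp in a free factor}

\begin{proof}[Proof of Theorem~\ref{thm:examples}(a)]
Let $A=\gen{a,b}<\PSL_2(\R)$ uniformize a once-punctured torus, and let it act on $\HH^3$. Choose $2(n-2)$ disjoint closed round discs inside a fundamental domain of $A$ in the upper half-plane, and pair them by Schottky generators. By the Klein--Maskit combination theorem \cite{Mas88}, we obtain a geometrically finite group $A*F_{n-2}\simeq F_n$ whose parabolic elements are conjugate to powers of $[a,b]$.

Primitive elements are nontrivial in the abelianization, so they are hyperbolic. A geometrically finite manifold has finitely many closed geodesics of bounded length, so the strong $Q$-conditions hold. But the proper free factor $A$ contains a parabolic element, so the representation is not primitive stable by Proposition~\ref{prop:easy}.
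\end{proof}

\subsection{No fixed threshold suffices}

Write $F_n=A*\gen t$ with $A$ of rank $n-1\geq2$. We will impose a relation $th_2t^{-1}=h_1$, with $h_1,h_2\in A$, that no simple element can use.

\begin{lemma}\label{lm:pinch}
If $u\in A$ is not simple in $A$, then no simple element of $F_n$ has a cyclically reduced form containing $tut^{-1}$ or $t^{-1}ut$ as a cyclic subword.
\end{lemma}

\begin{proof}
By symmetry, suppose that $w$ contains $tut^{-1}$. By Fact~\ref{fact:Wh}, choose a basis of $A$ in which the conjugacy class of $u$ has a $2$-connected Whitehead graph $W$. For $v,v'\in A$, the automorphism that fixes $A$ and sends $t$ to $vtv'$ replaces the syllable $u$ by $v'uv'^{-1}$, and cancels no letter $t^{\pm1}$. Choose $v'$ to make this syllable cyclically reduced, and then $v$ to minimize the cyclic length of the image of $w$. We still call this image $w$.

The Whitehead graph of $w$ contains a copy of $W$ with one edge subdivided by the vertex $t$. This subgraph is $2$-connected and contains every vertex except $t^{-1}$. If the only neighbor of $t^{-1}$ were a letter $x$ of $A$, then $t\mapsto x^{-1}t$ would shorten $w$. If its only neighbor were $t$, then the only neighbor of $t$ would be $t^{-1}$, as both vertices have the same degree, and this is false. So $t^{-1}$ has two distinct neighbors. The whole graph is therefore $2$-connected, and $w$ is not simple.
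\end{proof}

We use the following results on Kleinian groups.

\begin{fact}\label{fact:Klein}
Let $M$ be a compact orientable irreducible atoroidal $3$-manifold whose boundary is nonempty and consists of surfaces of negative Euler characteristic.
\begin{enumerate}[(i)]
\item (Thurston, see \cite{Mor84}.) The interior of $M$ has a convex cocompact hyperbolic structure. Every finitely generated subgroup of its holonomy group is convex cocompact.
\item (Ahlfors--Bers, and Canary \cite{Can01}.) The conformal boundary can be prescribed arbitrarily, and curves that are short enough on it are as short as desired on the boundary of the convex core.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:examples}(b)]
\emph{The manifold.} Let $V$ be a handlebody with $\pi_1V=A$. The curve graph of $\partial V$ contains curves arbitrarily far from the set of meridians \cite{Hem01}. Choose disjoint non-isotopic curves $c_1,c_2$ at distance at least $3$ from it, representing $h_1,h_2\in A$. By Fact~\ref{fact:Wh}, $h_1$ and $h_2$ are not simple in $A$. Neither are their nontrivial powers, as free factors are closed under taking roots.

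Identify annular neighborhoods of $c_1$ and $c_2$ so as to get an orientable manifold $M$, containing an incompressible annulus $\mathcal A$. With suitable orientations,
\[
\pi_1M=\gen{A,t\mid th_2t^{-1}=h_1}.
\]
The manifold $M$ is irreducible. An incompressible torus would give, after cutting along $\mathcal A$, an essential annulus in $V$ with boundary components parallel to $c_1$ or $c_2$. Such an annulus is disjoint from a meridian, obtained by boundary compression, contrary to the choice of the $c_i$. So $M$ is atoroidal. No component of $\partial V-(c_1\cup c_2)$ is a disc or an annulus. Hence all components of $\partial M$ have negative Euler characteristic, and the two curves of $\partial\mathcal A$ are essential and non-isotopic in $\partial M$.

Given $\varepsilon>0$, Fact~\ref{fact:Klein} provides a non-Fuchsian convex cocompact structure, whose convex core we identify with $M$, in which both curves of $\partial\mathcal A$ have length at most $\varepsilon$. Let $\rho$ be the composition $F_n\to\pi_1M\to\PSL_2(\C)$.

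\emph{Geodesics crossing $\mathcal A$ are long.} We claim that if $\varepsilon$ is small in terms of $\lambda$, then $\ell(g)>\lambda$ for every $g\in\pi_1M$ not conjugate into $A$.

Such a $g$ is hyperbolic in the Bass--Serre tree dual to $\mathcal A$. After conjugating $g$, the two ends of its axis in $\widetilde M\subset\HH^3$ are separated by the lift $\widetilde{\mathcal A}$ stabilized by $h_1$. Join the two boundary lines of $\widetilde{\mathcal A}$ by an $h_1$-equivariant family of geodesic segments. This gives a singular strip $\Sigma\subset\widetilde M$. By convexity of the displacement function, $h_1$ moves every point of $\Sigma$ by at most $\varepsilon$. The strips $\Sigma$ and $\widetilde{\mathcal A}$ are homotopic relative to their boundary by a homotopy with bounded tracks. By invariance of intersection numbers modulo $2$, the axis of $g$ meets $\Sigma$ at some point $x$.

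The isometries $h_1^j$ with $0\leq j\leq1/\varepsilon$ move $x$ by at most $1$, and so lie in a compact set that is fixed up to conjugacy. If $\varepsilon$ is small, the pigeonhole principle gives a nontrivial power $h$ of $h_1$ that moves every point within $\lambda$ of $x$ by less than the Margulis constant. If $\ell(g)\leq\lambda$, this applies to $g^{-1}x$, so both $h$ and $ghg^{-1}$ move $x$ by less than the Margulis constant. They then have the same axis. So $g$ preserves the axis of $h_1$, and $g$ and $h_1$ have a common nontrivial power. This is impossible since $h_1$ is elliptic in the Bass--Serre tree, and the claim follows.

\emph{Properties of $\rho$.} Let $w\in F_n$ be simple and not conjugate into $A$. By Lemma~\ref{lm:pinch}, its cyclically reduced form contains no $th_2^kt^{-1}$ and no $t^{-1}h_1^kt$ with $k\neq0$. By Britton's lemma, its image in $\pi_1M$ is not conjugate into $A$, and so $\ell(w)>\lambda$.

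As $A$ embeds in $\pi_1M$, no nontrivial simple element lies in $\ker\rho$. So $\rho$ is injective on every proper free factor, and convex cocompact on it by Fact~\ref{fact:Klein}(i). The simple elements of length at most $\lambda$ are conjugate into $A$, so they form finitely many conjugacy classes. In particular, the $Q_\lambda$-conditions hold.

On the other hand, $\rho(h_1^{-k}th_2^k)=\rho(t)$ for all $k$. We have $h_1\neq h_2$, since $\pi_1M$ contains no $\mathbb Z^2$. As roots are unique in $A$, the elements $h_2^kh_1^{-k}$ are distinct. By \eqref{eq:th}, the elements $h_1^{-k}th_2^k$ are primitive and pairwise non-conjugate. So $\rho$ fails the strong $Q$-conditions, and is not primitive stable.
\end{proof}

The proof shows that a fixed $\lambda$ does not suffice in Corollary~\ref{cor:PSL}(b) either.

\section{Dimensions two and three}\label{sec:lowdim}

\begin{proof}[Proof of Corollary~\ref{cor:Hd}]
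The case $n=2$ is contained in Theorem~\ref{thm:main}. For $n,d\geq3$, use Theorem~\ref{thm:examples}(a) and the inclusion $\HH^3\subset\HH^d$.

Let $d=2$, let $\rho$ satisfy the strong $Q$-conditions, and let $A$ and $t$ be as in \eqref{eq:th}. By Theorem~\ref{thm:main}, it is enough to show that $\rho$ is convex cocompact on $A$. We know that it is discrete and faithful on $A$, so otherwise the surface $\HH^2/A$ has a cusp. If this surface had a second end, the loop around the cusp would be primitive and parabolic. So it has finite area.

Let $\mathcal H$ be an $A$-invariant family of open horoballs with disjoint closures, whose complement $Y$ has a quotient of finite diameter $D$. For $x\in Y\cap tY$, there is $h\in A$ with $d(hx,t^{-1}x)\leq D$, that is, $d(thx,x)\leq D$. By \eqref{eq:th} and the strong $Q$-conditions, only finitely many $h$ occur, and each $th$ is hyperbolic. So $Y\cap tY$ accumulates at finitely many points of $\partial\HH^2$.

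Choose $H\in\mathcal H$ whose center $\xi$ is none of these points. A ray of the horocycle $\partial H$ lies in $Y$, so it eventually avoids $tY$. It is therefore eventually contained in a single horoball $H'\in t\mathcal H$. Then $H'$ is centered at $\xi$ and strictly contains $H$. The same argument applied to $\partial H'$ shows that $H$ strictly contains $H'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:PSL}]
(a) The set $\mathcal{PS}$ is open \cite{Min13}, and its points satisfy the strong $Q$-conditions. Conversely, suppose that these conditions hold near $\rho$, and let $A$ be a proper free factor of rank at least $2$. Then all representations of $A$ near $\rho|_A$ are discrete and faithful. Sullivan \cite{Sul85} proved that such a representation of a nonabelian free group is convex cocompact. So Theorem~\ref{thm:main} applies.

(b) Let $\rho$ be primitive displacing with constants $K,c$. Let $A$ and $t$ be as in \eqref{eq:th}, and $u\in A-\{1\}$. Then
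\[
d(o,to)+d(o,u^ko)\geq K\|tu^k\|-c=Kk\|u\|+O(1)
\]
as $k\to\infty$. So $u$ has stable length at least $K\|u\|$, which proves one direction.

Conversely, the stated condition implies the strong $Q$-conditions, so $\rho$ is discrete and faithful on each proper free factor $A$. The manifold $\HH^3/A$ is tame \cite{Ago04,CG06}, so its injectivity radius is bounded above on its convex core \cite{Can96}. If the core were noncompact, there would be essential loops of bounded length leaving every compact set. As there are no parabolic elements, these would represent infinitely many conjugacy classes of $A$. These classes stay distinct in $F_n$, since $A$ is a retract, contrary to the assumption. So Theorem~\ref{thm:main} applies.

(c) Let $\rho\in\partial\mathcal{PS}$, and let $U$ be a coordinate ball around $\rho$ in the complex manifold $\PSL_2(\C)^n$. Suppose that no representation in $U$ sends a primitive element to an element of finite order. For $w$ primitive, $\sigma\mapsto\tr^2\sigma(w)$ is holomorphic and nonconstant, hence open. It omits on $U$ the values $4\cos^2(\pi r)$ with $r\in(0,1)$ rational, so it omits all of $[0,4]$.

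The translation length $\ell_\sigma(w)$ is therefore $2\log|\mu|$, where $\mu$ is an eigenvalue with $|\mu|>1$ that is locally holomorphic in $\sigma$. So it is a positive pluriharmonic function on $U$. Choose $\sigma\in U\cap\mathcal{PS}$. Harnack's inequality gives $C$, independent of $w$, such that $\ell_\rho(w)\geq\ell_\sigma(w)/C$. Thus $\rho$ is primitive displacing, and $\rho\in\mathcal{PS}$ by Theorem~\ref{thm:main}. This is absurd, as $\mathcal{PS}$ is open.

Finally, suppose that $w$ and $t$ are distinct members of a basis and that $\sigma(w)^q=1$ with $q\geq1$. The transvection $t\mapsto tw^q$ fixes $\sigma$ and has infinite order in $\Out(F_n)$, so $[\sigma]$ lies in no domain of discontinuity. Closed conjugation-invariant sets have closed image in the character variety, so every boundary point of the primitive stable locus is the character of a point of $\partial\mathcal{PS}$. It is therefore a limit of such characters $[\sigma]$.
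\end{proof}

\section{Further questions}\label{sec:questions}

By Corollary~\ref{cor:PSL}(c), each component of a domain of discontinuity in $\chi(F_n,\PSL_2(\C))$ is contained in the primitive stable locus or is disjoint from its closure. We have not ruled out components of the second kind, so we do not prove that this locus is the largest domain of discontinuity. By Corollary~\ref{cor:PSL}(a), the strong $Q$-conditions would have to fail on a dense subset of such a component.

We also do not know whether parts (a) and (b) of Corollary~\ref{cor:PSL} hold for $\Isom(\HH^d)$ with $d\geq4$. By Theorem~\ref{thm:main}, what is missing concerns only the proper free factors: one needs substitutes for Sullivan's theorem and for the bound on the injectivity radius.

\begin{thebibliography}{CCMT15}

\bibitem[Ago04]{Ago04} I.~Agol, \emph{Tameness of hyperbolic 3-manifolds}, arXiv:math/0405568.

\bibitem[Arz06]{Arz06} G.~Arzhantseva, \emph{A dichotomy for finitely generated subgroups of word hyperbolic groups}, Contemp. Math. 394 (2006).

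\bibitem[Bow98]{Bow98} B.~Bowditch, \emph{Markoff triples and quasifuchsian groups}, Proc. London Math. Soc. 77 (1998).

\bibitem[CG06]{CG06} D.~Calegari and D.~Gabai, \emph{Shrinkwrapping and the taming of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 19 (2006).

\bibitem[Can96]{Can96} R.~Canary, \emph{A covering theorem for hyperbolic 3-manifolds and its applications}, Topology 35 (1996).

\bibitem[Can01]{Can01} R.~Canary, \emph{The conformal boundary and the boundary of the convex core}, Duke Math. J. 106 (2001).

\bibitem[CCMT15]{CCMT15} P.-E.~Caprace, Y.~Cornulier, N.~Monod and R.~Tessera, \emph{Amenable hyperbolic groups}, J. Eur. Math. Soc. 17 (2015).

\bibitem[CDP90]{CDP90} M.~Coornaert, T.~Delzant and A.~Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem[Fl\'e25]{Fle25} B.~Fl\'echelles, \emph{Primitive stability and the $Q$-conditions for the rank two free group in hyperbolic $d$-space}, arXiv:2507.09771.

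\bibitem[Hem01]{Hem01} J.~Hempel, \emph{3-manifolds as viewed from the curve complex}, Topology 40 (2001).

\bibitem[KW03]{KW03} I.~Kapovich and R.~Weidmann, \emph{Nielsen methods and groups acting on hyperbolic spaces}, Geom. Dedicata 98 (2003).

\bibitem[LX20]{LX20} J.~Lee and B.~Xu, \emph{Bowditch's Q-conditions and Minsky's primitive stability}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem[Lup15]{Lup15} D.~Lupi, \emph{Primitive stability and Bowditch conditions for rank 2 free group representations}, PhD thesis, University of Warwick, 2015.

\bibitem[Mas88]{Mas88} B.~Maskit, \emph{Kleinian groups}, Springer, 1988.

\bibitem[Min13]{Min13} Y.~Minsky, \emph{On dynamics of $\Out(F_n)$ on $\PSL_2(\C)$ characters}, Israel J. Math. 193 (2013).

\bibitem[Mor84]{Mor84} J.~Morgan, \emph{On Thurston's uniformization theorem for three-dimensional manifolds}, in The Smith conjecture, Academic Press, 1984.

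\bibitem[Rem23]{Rem23} U.~Remfort-Aurat, \emph{On some stable representations of hyperbolic groups}, arXiv:2310.19329.

\bibitem[Sch22]{Sch22} S.~Schlich, \emph{Equivalence of primitive-stable and Bowditch actions of the free group of rank two on Gromov-hyperbolic spaces}, preprint, 2022.

\bibitem[Sch25]{Sch25} S.~Schlich, \emph{Bowditch representations in Gromov-hyperbolic spaces: characterizations, dynamics of $\Out(\mathbb F_2)$ and recognition}, arXiv:2511.10551.

\bibitem[Ser19]{Ser19} C.~Series, \emph{Primitive stability and Bowditch's BQ-condition are equivalent}, arXiv:1901.01396.

\bibitem[Sou08]{Sou08} J.~Souto, \emph{The rank of the fundamental group of certain hyperbolic 3-manifolds fibering over the circle}, Geom. Topol. Monogr. 14 (2008).

\bibitem[Sta99]{Sta99} J.~Stallings, \emph{Whitehead graphs on handlebodies}, in Geometric group theory down under, de Gruyter, 1999.

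\bibitem[Sul85]{Sul85} D.~Sullivan, \emph{Quasiconformal homeomorphisms and dynamics II}, Acta Math. 155 (1985).

\bibitem[TWZ08]{TWZ08} S.~P.~Tan, Y.~L.~Wong and Y.~Zhang, \emph{Generalized Markoff maps and McShane's identity}, Adv. Math. 217 (2008).

\bibitem[Whi02]{Whi02} M.~White, \emph{Injectivity radius and fundamental groups of hyperbolic 3-manifolds}, Comm. Anal. Geom. 10 (2002).

\end{thebibliography}

\end{document}
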